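# The Approximation Threshold of Submodular Maximization over Sliding Windows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the maximization of a monotone submodular function under a cardinality constraint $k$ over the last $W$ elements of a stream. Epasto, Lattanzi, Vassilvitskii and Zadimoghaddam obtained ratio $1/3-\varepsilon$ with memory independent of $W$, and ratio $1/2-\varepsilon$ with memory proportional to $\sqrt W$. We determine the optimal ratio for every memory exponent below one. There is a constant $\alpha^*$ such that ratio $\alpha^*-\varepsilon$ is achieved deterministically with memory nearly linear in $k$ and independent of $W$, while ratio $\alpha^*+\varepsilon$ requires memory $\Omega(\varepsilon\sqrt W/k)$, even with randomization and unlimited computation. The constant is the limit of an explicit sequence of linear programs, and $0.45\le\alpha^*<0.485$. In particular, sliding windows are strictly harder than insertion-only streams for this problem.

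## 1. Introduction

Let $f$ be a monotone submodular function with $f(\emptyset)=0$, and write $f(S\mid X)=f(S\cup X)-f(X)$. Elements arrive one at a time, and the *window* consists of the last $W$ of them. Let $\mathrm{OPT}$ be the largest value of a set of at most $k$ elements of the window. An algorithm has *ratio* $\alpha$ if, on every stream and at every time, it reports such a set with expected value at least $\alpha\cdot\mathrm{OPT}$. Let $\Phi$ be the ratio of the largest to the smallest positive singleton value.

We use the standard element-store model [10]. The algorithm may evaluate $f$ on any set made of stored elements and the arriving element, and it reports a set of stored elements. Its *memory* is the number of elements it stores. Our lower bound allows unlimited auxiliary memory and computation. Section 4.5 gives a version that counts bits instead.

### Previous results

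In insertion-only streams the threshold is $1/2$. Badanidiyuru, Mirzasoleiman, Karbasi and Krause [2] achieved $1/2-\varepsilon$. Feldman, Norouzi-Fard, Svensson and Zenklusen [9] showed that, for large $k$, ratio $1/2+\varepsilon$ on streams of length $W$ requires memory $\Omega(\varepsilon W/k^3)$.

For sliding windows, Epasto, Lattanzi, Vassilvitskii and Zadimoghaddam [7] gave two algorithms:

- ratio $1/3-\varepsilon$ with memory $O(k\log^2(k\Phi)/\varepsilon^2)$, using smooth histograms [4];
- ratio $1/2-\varepsilon$ with memory $O(\sqrt W\,k^2\log(k\Phi)/\varepsilon)$.

Chen, Nguyen and Zhang [6] concurrently obtained $1/4-\varepsilon$, and Borassi et al. [3] later developed an alternative to histograms. The fully dynamic $(1/2-\varepsilon)$-approximations [11, 12] store the whole window. The sketches of [8] apply to explicitly given coverage functions.

To our knowledge, no ratio above $1/3$ was known with memory $o(\sqrt W)$, and no hardness below $1/2$ was known. Separations between sliding windows and insertion-only streams are known for some other problems, such as interval selection [1].

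### New results

**Theorem 1.** There is a constant $\alpha^*$, with $0.45\le\alpha^*<0.485$, such that the following hold for every $\varepsilon>0$.

**(a)** For all $k$ and $W$, a deterministic algorithm achieves ratio $\alpha^*-\varepsilon$ while storing $O_\varepsilon(k\log(2k\Phi))$ elements and numbers. It makes $O_\varepsilon(\log(2k\Phi))$ oracle calls per arrival in the worst case, and $O(k)$ further calls to report a solution.

**(b)** For all $k\ge k_0(\varepsilon)$, every randomized algorithm with ratio $\alpha^*+\varepsilon$ uses memory $\Omega(\varepsilon\sqrt W/k)$, even on instances with $\Phi=O(k/\varepsilon)$.

Together with the second algorithm of [7] and the hardness of $1/2$, this gives the whole trade-off.

**Corollary 2.** Fix $0\le\beta<1$ and allow memory $W^\beta\cdot\mathrm{poly}(k,\log\Phi)$. The supremum of the ratios achievable for all $k$ is $\alpha^*$ if $\beta<1/2$, and $1/2$ if $\beta\ge1/2$.

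So the exponent $1/2$ in [7] is optimal, and every smaller exponent gives the same ratio as exponent zero.

There are two limitations. The dependence on $\varepsilon$ in (a) comes from Ramsey's theorem and is enormous, so the algorithm is not practical. We also have no closed form for $\alpha^*$, although (1) below determines it to any desired precision.

## 2. The constant

Consider a long stretch of similar elements. An algorithm with little memory can keep some *early* representatives from the beginning of the stretch and some *late* ones from its end. Suppose the window eventually starts in the middle. The optimum then consists of a part $O_1$ inside the stretch and a part $O_2$ after it.

The elements of $O_1$ were compared only with the early representatives, which have expired. The algorithm must use the late representatives instead, and it can then collect half of the marginal value of $O_2$. The next definition records what is known in this situation.

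Call a function on an integer box *DR* (for diminishing returns) if each of its forward differences is nonnegative, and nonincreasing in every coordinate.

**Definition.** Let $n\ge2$ and $m=n^2$. An *$n$-template* is a function $F:\{0,\dots,m\}^2\times\{0,1\}^2\to[0,1]$ such that:

- **(T1)** $F(0,0,0,0)=0$ and $F(0,0,1,1)=1$.
- **(T2)** $F$ is DR.
- **(T3)** $F(e,x,0,0)$ depends only on $e+x$. We denote it by $\varphi(e+x)$.
- **(T4)** $F(e,0,1,0)-F(e,0,0,0)\le n\,[F(e,1,0,0)-F(e,0,0,0)]$ for all $e$.

Its *value* is $\frac12[F(0,n,0,0)+F(0,n,0,1)]$. Let $\lambda_n$ be the minimum value of an $n$-template.

Here $e$ and $x$ count early and late bundles of about $|O_1|/n$ elements each. The last two coordinates indicate the presence of $O_1$ and $O_2$. The number $\lambda_n$ is the optimum of a linear program with $O(n^4)$ variables. The template $F(e,x,y,z)=z$ shows that $\lambda_n\le1/2$.

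**Proposition 3.** For all $n\ge2$ and $\varepsilon>0$, ratio $\lambda_n-2/n-\varepsilon$ is achievable with the resources of Theorem 1(a), the constants depending on $n$ and $\varepsilon$.

**Proposition 4.** For all $n\ge2$, $\varepsilon>0$ and $k\ge k_0(n,\varepsilon)$, ratio $\lambda_n+1/n+\varepsilon$ requires memory $\Omega(\varepsilon\sqrt W/k)$, even when $\Phi=O(k/\varepsilon)$.

Fix a large $k$ and let $W\to\infty$. The two propositions give $\lambda_n-2/n\le\lambda_{n'}+1/n'$ for all $n,n'$. Hence $\alpha^*:=\lim_n\lambda_n$ exists, and

$$\lambda_n-2/n\le\alpha^*\le\lambda_n+1/n. \tag{1}$$

Parts (a) and (b) of Theorem 1 follow by taking $n$ large. Sections 3 and 4 prove the propositions, and Section 5 proves the numerical bounds.

## 3. The algorithm

Fix $n\ge2$ and $0<\varepsilon\le1/3$. An *$\eta$-approximate template* satisfies (T1) and (T2) exactly, and satisfies the equalities (T3) and inequalities (T4) up to additive error $\eta$. By compactness we can fix $0<\delta\le\varepsilon$ such that every $5n\delta$-approximate template has value at least $\lambda_n-\varepsilon$.

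In this section, *bounded* means bounded by a function of $n$ and $\varepsilon$. The main step is the following lemma.

**Lemma 5.** Let $k\ge n(n+1)$, and let $g$ be monotone submodular with $g(\emptyset)=0$ and values in $[0,1]$. Using $O_{n,\varepsilon}(k)$ storage and a bounded number of oracle calls per arrival, one can maintain a bounded number of *candidates*, each a set of at most $(1+4/n)k$ elements, with the following property.

Whenever a suffix of the stream read so far contains a set $O$ with $|O|\le k$ and $g(O)=1$, that suffix contains a candidate of value at least $\lambda_n-2\varepsilon$.

### 3.1 Sieves and histories

We use the threshold algorithm of [2], analyzed as in [7, Lemma 4.1].

**Lemma 6.** Let $h$ be monotone submodular with $h(\emptyset)=0$ and values in $[0,1]$, and let $b\ge1$ be an integer. There is an insertion-only algorithm $\mathrm{Sieve}(h,b)$ that stores $O(b/\delta)$ elements and evaluates $h$ at most $O(1/\delta)$ times per arrival. Its solution $S$ has size at most $b$ and never decreases in value. For every set $O$ of elements it has read,

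$$h(S)\ge\frac{b}{b+|O|}\,h(O)-\delta .$$

*Proof.* For each $\tau=j\delta/b$ with $1\le j\le1/\delta$, keep a set $S_\tau$. Add an arriving element to it if $|S_\tau|<b$ and the element's marginal value is at least $\tau$. Let $S$ be the best of these sets.

Put $y=b\,h(O)/(b+|O|)$. We may assume $y\ge\delta$, so some threshold satisfies $y-\delta<b\tau\le y$. If $|S_\tau|=b$, then $h(S_\tau)\ge b\tau$. Otherwise every element of $O$ has marginal value below $\tau$ with respect to $S_\tau$, so $h(S_\tau)\ge h(O)-|O|\tau\ge y$. ∎

For a *level* $\ell\in\{1,\dots,n\}$ define the budgets

$$b_\ell=\left\lceil\frac{\ell k}{n(n-1)}\right\rceil,\qquad c_\ell=\left\lceil k-\frac{(\ell-1)k}{n}\right\rceil .$$

Since $k\ge n(n+1)$,

$$nb_\ell+c_\ell\le k+\frac{k}{n-1}+\frac kn+n+1\le(1+4/n)k. \tag{2}$$

A *history* of length $d$ is a sequence $(\mu_1,\ell_1),\dots,(\mu_d,\ell_d)$. Here $n=\ell_0\ge\ell_1\ge\dots\ge\ell_d\ge1$, and $\mu_j$ is a probability distribution on sets of size at most $b_{\ell_j}$. Given a history, draw $B_j\sim\mu_j$ independently and write $B_I=\bigcup_{j\in I}B_j$.

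An index set $K\subseteq[d]$ is *homogeneous* if $|K|=2m+1$ and

$$|\mathbb E\,g(B_I)-\mathbb E\,g(B_{I'})|\le\delta\qquad\text{for all }I,I'\subseteq K\text{ with }|I|=|I'|.$$

Color each $I$ by $\lfloor\mathbb E\,g(B_I)/\delta\rfloor$, and apply the hypergraph Ramsey theorem once for each size $1,\dots,2m+1$. This gives a bounded $D$ such that every history of length $D$ has a homogeneous set.

Finally, for each finite number of points, fix a finite $\delta$-net in the $L^1$ norm of the probability distributions on those points. We call its members *net distributions*.

### 3.2 The data structure

The structure is a tree whose layers alternate between *scanners* and *repeaters*. Every node has a fixed history and reads an interval of consecutive arrivals. The root is a scanner with the empty history, and it reads the whole stream.

**Scanners.** A scanner has a history $H$ of length $d<D$. For every level $\ell\le\ell_d$ and every net distribution $w$ on the subsets of $[d]$, it runs $\mathrm{Sieve}(g_w,b_\ell)$, where

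$$g_w(S)=\sum_{I\subseteq[d]}w_I\,\mathbb E\,g(S\mid B_I).$$

It also keeps a *record* for each sieve, which is an earlier solution of that sieve.

The scanner divides its input into *epochs*. It first feeds each arrival to its sieves. A new epoch begins with this arrival if it is the scanner's first, or if the $g_w$-value of some sieve now exceeds that of its record by more than $\delta$. When an epoch begins, the scanner does two things:

1. It sets every record to the current solution of its sieve.
2. For every level $\ell\le\ell_d$ and every net distribution $\mu$ on the level-$\ell$ records, it creates a child repeater with history $H,(\mu,\ell)$.

These children read exactly the arrivals of this epoch, including the first.

**Repeaters.** A repeater whose history has length $D$ is a *leaf* and does nothing with its input. A repeater whose history has length $i<D$ divides its input among consecutive *attempts*. Each attempt is a fresh child scanner with the same history as the repeater.

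After an arrival has been passed down the tree, every non-leaf repeater that read it tests its current attempt. The attempt *succeeds* if some leaf below it read this arrival and has a history with a homogeneous set $K$ whose median is $i$. In that case the repeater fixes one such leaf and set $K$, and acts as follows.

1. It ends the attempt. The next arrival it reads, if any, starts a new attempt.
2. It deletes its previous successful attempt, with everything below or attached to it.
3. It attaches the following *finishers* to the attempt that has just succeeded.
   - A *plain finisher* runs $\mathrm{Sieve}(g,k)$. Its candidate is its solution.
   - For every $n$-element set $I\subseteq\{j\in K:j>i\}$ and every possible outcome $X$ of $B_I$, a finisher runs $\mathrm{Sieve}(g(\cdot\mid X),c_{\ell_i})$. Its candidate is the union of $X$ and its solution.

A finisher reads **all** later arrivals of the stream until it is deleted. One additional plain finisher reads the stream from the beginning. Nothing is deleted except by step 2. In particular, the repeaters of a finished epoch remain stored, with their remaining attempts and finishers.

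**Resources.** A scanner has a bounded number of sieves, and their values increase within $[0,1]$. It therefore has a bounded number of epochs and children. A repeater stores at most two attempts, and the tree has depth at most $2D$.

So the numbers of nodes, sieves and finishers are bounded, and each holds $O_{n,\varepsilon}(k)$ elements. All distributions have bounded support, so each expectation is computed exactly with a bounded number of oracle calls. The candidates have the required size by (2), because levels do not increase along a history.

### 3.3 Proof of Lemma 5

We first show that one of the distributions created at the start of an epoch can stand in for any set that arrives during that epoch.

**Lemma 7.** Consider a scanner with a history of length $d$, one of its epochs $J$, a level $\ell\le\ell_d$, and a set $O'\subseteq J$ with $|O'|\le\ell k/n$. One of the level-$\ell$ distributions $\mu$ created for $J$ satisfies, for an independent $B\sim\mu$,

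$$\mathbb E\,g(B\mid B_I)\ge\tfrac1n\,\mathbb E\,g(O'\mid B_I)-4\delta\qquad\text{for all }I\subseteq[d]. \tag{3}$$

*Proof.* Consider the zero-sum game in which the maximizer picks a level-$\ell$ record $B$ and the minimizer picks $I$. The payoff is $\mathbb E\,g(B\mid B_I)-\frac1n\mathbb E\,g(O'\mid B_I)$, which lies in $[-1,1]$.

Let $w$ be a net distribution. Since $|O'|\le(n-1)b_\ell$, the sieve for $(w,\ell)$ has value at least $g_w(O')/n-\delta$ after the last arrival of $J$. Its record is within $\delta$ of that value, and so earns at least $-2\delta$ against $w$.

Hence every mixed strategy of the minimizer has a response earning at least $-3\delta$. By the minimax theorem, some distribution on records earns at least $-3\delta$ against every $I$. The nearest net distribution earns at least $-4\delta$. ∎

Now let the suffix in Lemma 5 consist of the arrivals after time $t_0$. If $t_0=0$, the additional plain finisher has value at least $1/2-\delta\ge\lambda_n-\varepsilon$. Assume $t_0\ge1$.

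We walk down the currently stored tree from the root, visiting only nodes that read arrival $t_0$. At a scanner with a history of length $i-1$, let $J_i$ be its epoch containing arrival $t_0$, and put

$$\ell_i=\max\{1,\lceil n\,|O\cap J_i|/k\rceil\}.$$

The epochs along the walk are nested, so $\ell_i\le\ell_{i-1}$. Move to the child repeater given by Lemma 7 for the epoch $J_i$, the level $\ell_i$ and the set $O\cap J_i$. If this repeater is not a leaf and its attempt that read arrival $t_0$ is still stored, move to that attempt and continue. The walk ends in one of two ways.

**Case 1: the walk reaches a leaf.** The leaf's history has a homogeneous set, with some median $i<D$. The leaf read arrival $t_0$, so the attempt of the $i$-th repeater on the walk succeeded at time $t_0$. That attempt lies on the walk and is still stored. Its plain finisher has read exactly the suffix, and so has value at least $1/2-\delta$.

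**Case 2: the $i$-th repeater has deleted the attempt that read arrival $t_0$.** Then this repeater stores a later successful attempt, which began after $t_0$ and ended within $J_i$. Take the leaf history and homogeneous set fixed at that success. This history extends the history of the repeater.

Write $K=K^-\cup\{i\}\cup K^+$, where $K^-$ consists of the $m$ indices below $i$ and $K^+$ of the $m$ indices above it. Put $O_1=O\cap J_i$ and $O_2=O\setminus J_i$. Then:

- For $j\in K^+$, every outcome of $B_j$ consists of elements read by the successful attempt. It therefore lies in the suffix.
- All of $O_2$ arrives after $J_i$, so the finishers of this attempt have read it.
- We have $|O_2|\le k-|O_1|\le c_{\ell_i}$.

Let $I_e^-$ and $I_x^+$ be the first $e$ and the first $x$ indices in independent uniformly random orderings of $K^-$ and $K^+$. With the convention $X^1=X$ and $X^0=\emptyset$, define

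$$F(e,x,y,z)=\mathbb E\,g\big(B_{I_e^-}\cup B_{I_x^+}\cup O_1^y\cup O_2^z\big).$$

We claim that $F$ is a $5n\delta$-approximate template. Condition (T1) is immediate.

By symmetry, the forward difference of $F$ in $e$ is the expected marginal value of $B_j$, where $j$ is the last index in the ordering of $K^-$. The same holds for $x$ and $K^+$. So (T2) follows from the monotonicity and submodularity of $g$.

Homogeneity gives (T3) up to $\delta$. For $I\subseteq K^-$ with $|I|=e$, inequality (3) for $\mu_i$ and homogeneity give

$$\mathbb E\,g(O_1\mid B_I)\le n\big[\mathbb E\,g(B_{I\cup\{i\}})-\mathbb E\,g(B_I)+4\delta\big]\le n\big[F(e,1,0,0)-\mathbb E\,g(B_I)+5\delta\big].$$

Averaging over $I$ gives (T4) up to $5n\delta$. This proves the claim, so $F$ has value at least $\lambda_n-\varepsilon$.

For each outcome $X$ of $B_{I_n^+}$, the corresponding finisher has a candidate inside the suffix. By Lemma 6, its value is at least

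$$g(X)+\tfrac12\,g(O_2\mid X)-\delta=\tfrac12\big[g(X)+g(X\cup O_2)\big]-\delta .$$

The expectation of the right side is the value of $F$ minus $\delta$. So some candidate has value at least $\lambda_n-2\varepsilon$. ∎

### 3.4 Proof of Proposition 3

First let $k\ge n(n+1)$. For each integer power $v$ of $1+\varepsilon$, run the structure of Lemma 5 on $g=\min\{1,f/v\}$. Start it at the first arrival whose singleton value lies in $[\varepsilon v/k,\,2v]$. Only $O_\varepsilon(\log(2k\Phi))$ copies are ever started.

Suppose $\mathrm{OPT}>0$, and choose $v$ with $(1+\varepsilon)v\le\mathrm{OPT}<(1+\varepsilon)^2v\le2v$. Every window element has singleton value at most $2v$. So any window element that precedes the start of copy $v$ has singleton value below $\varepsilon v/k$.

Removing such elements from an optimal set leaves a set of value at least $v$. This set lies in the part of the window read by copy $v$, which is a suffix of that copy's stream. By Lemma 5, the window contains a candidate of $f$-value at least $(\lambda_n-2\varepsilon)v$.

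To report a solution, take the best candidate contained in the window. If it has more than $k$ elements, order them arbitrarily and keep the $k$ with the largest marginal values with respect to their predecessors. By submodularity this keeps at least a $1/(1+4/n)$ fraction of the value. Since $\lambda_n\le1/2$, the ratio is at least $\lambda_n-2/n-O(\varepsilon)$.

Now let $k<N:=n(n+1)$. Replace each arrival by $N$ copies. For a set $S$ of copies, let $f'(S)=\mathbb E f(R)$, where $R$ contains each original element independently with probability equal to the fraction of its copies in $S$. The function $f'$ is monotone submodular and has the same $\Phi$. With budget $Nk$ and window length $NW$, its optimum is at least $\mathrm{OPT}$.

Run the algorithm above on $f'$. Its solution is a fractional vector of total weight at most $k$. Pipage rounding [5] turns such a vector into a set of at most $k$ elements of its support, with value at least $\mathbb E f(R)$. All sets involved have bounded size, so the rounding and each evaluation of $f'$ take a bounded number of calls to $f$.

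Rescaling $\varepsilon$ completes the proof. ∎

## 4. The lower bound

We turn an optimal template into a hard instance. The idea of hiding optimal elements among indistinguishable decoys comes from insertion-only lower bounds [13, 10, 9]. We also hide the start of the window. Each kind of hiding multiplies the stream length by roughly the memory size, which produces the exponent $1/2$.

Fix $n$ and a small $\varepsilon>0$. All $o(1)$ terms refer to $k\to\infty$.

### 4.1 Extending the template and splitting the budget

Let $F$ be an optimal $n$-template. For all integers $e,x\ge0$ put

$$\bar F(e,x,y,z)=\min\Big\{1,\;F\big(\min(e,m),\min(x,m),y,z\big)+\frac{e+x}{m}\Big\}.$$

This function satisfies (T1) and (T2). It equals $1$ when $e+x\ge m$, so it also satisfies (T3). Write $\bar\varphi(e+x)=\bar F(e,x,0,0)$.

Condition (T4) holds as well. If $\bar\varphi(e+1)=1$, its left side is at most $1-\bar\varphi(e)=\bar\varphi(e+1)-\bar\varphi(e)$. Otherwise $\bar\varphi(e)$ and $\bar\varphi(e+1)$ are not truncated, and (T4) is inherited from $F$. The value of $\bar F$ is at most $\lambda_n+1/n$.

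For $z\in\{0,1\}$ set

$$a_z=\bar F(0,n,0,z)+(1+z)\varepsilon,\qquad p_z=n\big[\bar F(0,n+1,0,z)-\bar F(0,n,0,z)\big]+\varepsilon .$$

Then $a_1>a_0$ and $p_z>0$. By concavity,

$$\bar F(0,j,0,z)\le a_z+p_z\,(j/n-1)\qquad\text{for all }j\ge0. \tag{4}$$

Split the budget by setting

$$c=\frac{2(p_0+p_1)}{a_1-a_0},\qquad k_1=\left\lfloor\frac{ck}{1+c}\right\rfloor,\qquad k_2=k-k_1 .$$

Both parts are linear in $k$, and $k_1/k_2\to c$.

### 4.2 An insertion-only function that is hard for every budget

We need one function that matches Lemma 6 for all budgets simultaneously. The case $\sigma=1$ below corresponds to the hardness of $1/2$ proved in [9] with a different coverage function.

**Lemma 8.** Take $k_2$ disjoint ordered *batches*, each containing one *hidden* element and any number of *decoys*. Let $O_2$ be the set of hidden elements, and let $\theta=k_2^{-1/2}$. There is a random set $Z$ such that $\zeta(S)=\Pr[S\cap Z\ne\emptyset]$ has the following properties.

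1. $\zeta(O_2)\ge1-\theta$.
2. If $S$ consists of at most $\sigma k_2$ decoys, then $\zeta(S)\le\frac{\sigma}{1+\sigma}+\theta$.
3. If $S$ lies in the first $j$ batches and contains no hidden element of the first $j-1$, then $\zeta(S)$ depends only on how many elements $S$ has in each batch.

*Proof.* Every element independently tosses a coin that shows heads with probability $\theta$. Choose a batch $i$ uniformly at random. The *live* batches run from $i$ up to and including the first batch $j\ge i$ whose hidden element shows heads, or to the last batch if there is none. Let $Z$ consist of the elements of live batches that show heads.

For (1), the probability that $Z$ misses $O_2$ is

$$\frac1{k_2}\sum_{i=1}^{k_2}(1-\theta)^{k_2-i+1}\le\frac1{\theta k_2}=\theta .$$

For (3), which of the first $j$ batches are live is determined by $i$ and the hidden coins of the first $j-1$ batches. These are independent of the coins of $S$.

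For (2), extend the hidden coins to an infinite sequence. Let $\Lambda\ge1$ be the number of tosses from position $i$ up to the first head. It is geometric and independent of $i$. Given $\Lambda$, each batch is live with probability at most $\Lambda/k_2$, so the expected number of elements of $S$ in live batches is at most $\sigma\Lambda$. The inequalities of Jensen and Bernoulli give

$$1-\zeta(S)\ge\mathbb E\,(1-\theta)^{\sigma\Lambda}=\frac{\theta(1-\theta)^\sigma}{1-(1-\theta)^{1+\sigma}}\ge\frac{(1-\theta)^{1+\sigma}}{1+\sigma}\ge\frac1{1+\sigma}-\theta .\qquad∎$$

### 4.3 The objective

The ground set consists of *early decoys*, *late decoys*, a set $O_1$ of $k_1$ hidden elements, and the batches of Lemma 8. For a set $S$, let $e$, $x$ and $y$ count its early decoys, late decoys and elements of $O_1$. Let $\zeta=\zeta(S)$, which depends only on the part of $S$ in the batches of Lemma 8.

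Put $q=n/k_1$. With independent binomial variables, define

$$G(e,x,\cdot,\cdot)=\mathbb E\,\bar F\big(\mathrm{Bin}(e,q),\mathrm{Bin}(x,q),\cdot,\cdot\big),$$

and extend $G$ bilinearly to $[0,1]^2$ in its last two arguments. By (T3), $G(e,x,0,0)$ depends only on $e+x$. Writing $\Delta$ for the forward difference, let

$$d(e)=G(e+1,0,0,0)-G(e,0,0,0)=q\,\mathbb E\,\Delta\bar\varphi(\mathrm{Bin}(e,q)).$$

Let $L=\lceil k/\varepsilon\rceil$ and $\rho(j)=2(1-2^{-j/L})$. With $t_+=\max\{t,0\}$, the objective $f$ is given by

$$f_0(S)=G\Big(e,x,\frac{(y-1)_+}{k_1},\zeta\Big)+\mathbf 1[y\ge1]\,d(e),\qquad f(S)=\min\{1,\;f_0(S)+\rho(|S|)\}.$$

The term $d(e)$ makes a single hidden element look exactly like an early decoy. The term $\rho$ repairs the small violations of monotonicity and submodularity that this causes.

**Lemma 9.** For all sufficiently large $k$:

1. $f$ is monotone submodular, $f(\emptyset)=0$, and $\Phi\le L$.
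2. $f(S)$ is one and the same function of $|S|$ on all sets of early and late decoys, and on all sets consisting of early decoys and one element of $O_1$.
3. $f(O_1\cup O_2)\ge1-\varepsilon$.
4. If $|S|\le k$ and $S$ contains no hidden element and no early decoy, then $f(S)\le\lambda_n+1/n+4\varepsilon$.

*Proof.* (1) The $f_0$-marginal of an element of $O_1$ is $d(e)$ if $y=0$. If $y\ge1$, it is

$$h(e,x,\zeta)=\big[G(e,x,1,\zeta)-G(e,x,0,\zeta)\big]/k_1 .$$

By (T2), both $d$ and $h$ are nonnegative and nonincreasing in each argument. By (T4), $h(e,x,\zeta)\le h(e,0,0)\le d(e)$. So this marginal is nonnegative and never increases as $S$ grows.

Now fix $y$ and consider the elements outside $O_1$. The first term of $f_0$ is an average of functions of the form

$$S\mapsto\bar F\big(|S\cap E'|,\,|S\cap X'|,\,y',\,\mathbf 1[S\cap Z\ne\emptyset]\big),$$

where $E'$ and $X'$ are sets of early and late decoys and $y'\in\{0,1\}$. Each such function is monotone submodular by (T2). For the second term, $\Delta^2\bar\varphi\in[-1,0]$ gives

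$$\Delta d(e)=q^2\,\mathbb E\,\Delta^2\bar\varphi(\mathrm{Bin}(e,q))\ge-q^2,\qquad \Delta^2d(e)=q^3\,\mathbb E\,\Delta^3\bar\varphi(\mathrm{Bin}(e,q))\le q^3 .$$

Thus all marginals of $f_0$ are at least $-q^2$, and all its second differences are at most $q^3$.

For $j\le L+1$ we have $\Delta\rho(j)\ge1/(4L)$ and $\Delta^2\rho(j)\le-1/(8L^2)$. Since $q=O(1/k)$ and $L=O(k)$, these terms dominate for large $k$. Hence $f_0+\rho$ is monotone submodular on sets of size at most $L+2$, and so is its truncation $f$.

Since $\rho(L)=1$ and $f_0\ge0$, we have $f(S)=1$ whenever $|S|\ge L$. So $f$ is monotone submodular everywhere. Singleton values lie between $\rho(1)\ge1/L$ and $1$, which gives $\Phi\le L$.

(2) On all these sets, $f_0(S)=G(|S|,0,0,0)$.

(3) We have $f_0(O_1\cup O_2)\ge G(0,0,1-1/k_1,\zeta(O_2))\ge(1-1/k_1)(1-\theta)=1-o(1)$.

(4) Put $c'=k_1/k_2$, $u=x/k_1-1$, and $\sigma=(k-x)/k_2=1-c'u\ge0$. Taking expectations in (4) gives $G(0,x,0,z)\le a_z+p_zu$ for $z\in\{0,1\}$. Lemma 8(2) and $\rho(k)\le2\varepsilon$ then yield

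$$f(S)\le\frac{(a_0+p_0u)+\sigma(a_1+p_1u)}{1+\sigma}+\theta+2\varepsilon .$$

Let $a=(a_0+a_1)/2\le\lambda_n+1/n+\frac32\varepsilon$. Expanding,

$$(a_0+p_0u)+\sigma(a_1+p_1u)-(1+\sigma)a=u\Big[p_0+p_1-\frac{c'(a_1-a_0)}2\Big]-c'p_1u^2 .$$

The bracket is $o(1)$ by the choice of $c$, and $u\in[-1,1/c']$ is bounded. Hence $f(S)\le a+2\varepsilon+o(1)$. ∎

### 4.4 Proof of Proposition 4

Consider an algorithm with memory $s\ge1$. Let $N=\lceil s/\varepsilon\rceil$ and suppose that $k^2N^2\le W$. We show that its ratio is at most $\lambda_n+1/n+O(\varepsilon)$.

**The stream.** Elements are named by their arrival times, and every batch has length $kN$.

- *Phase 1* consists of $N$ groups of $k_1$ batches each. A group $i$ is chosen uniformly at random. Each of its batches contains one element of $O_1$. All other elements of groups $1,\dots,i$ are early decoys. All elements of later groups are late decoys.
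- *Phase 2* consists of the $k_2$ batches of Lemma 8, in order.
- Further late decoys then arrive until the window has length $W$ and begins at the first element of group $i$.

The position of each hidden element in its batch is uniform and independent of everything else. The two phases have total length at most $k^2N^2\le W$. So the final window contains $O_1\cup O_2$, and $\mathrm{OPT}\ge1-\varepsilon$.

**The null run.** Fix the algorithm's coins. For each $i$, let the *null run* be its run on the stream in which every hidden element is replaced by a decoy of its batch. The hidden elements stay in the ground set but never arrive.

The null run does not depend on the hidden positions. By Lemma 9(2), it does not depend on $i$ either until phase 1 has ended. Consider two bad events:

- At the end of some batch that has a hidden position, the null run stores the element in that position. This has probability at most $k\cdot s/(kN)\le\varepsilon$.
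- At the end of phase 1, the null run stores an element of group $i$. This has probability at most $s/N\le\varepsilon$.

Suppose neither event occurs. We show by induction over the oracle calls that the real run coincides with the null run. As long as the runs agree, the only hidden element a query can contain is that of the current batch. If that batch lies in group $i$, no late decoy has arrived yet, and the answers agree by Lemma 9(2). If it lies in phase 2, they agree by Lemma 8(3).

So the final output contains no hidden element and no element of group $i$. All other early decoys have expired. By Lemma 9(4), the output has value at most $\lambda_n+1/n+4\varepsilon$.

Since $f\le1$, the expected value of the output is at most $\lambda_n+1/n+6\varepsilon$. By averaging, the same bound holds for some fixed stream, in expectation over the algorithm's coins. Rescaling $\varepsilon$ proves the proposition. ∎

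The same argument applies to phase 2 alone, with $f=\zeta$ and $k_2=k$. It shows that ratio $1/2+\varepsilon$ requires memory $\Omega(\varepsilon W/k^2)$ for large $k$, with $\Phi\le k^{3/2}$. This is the hardness of [9] in the form needed for Corollary 2.

### 4.5 Counting bits

The bound also holds if the algorithm keeps an arbitrary state of $s$ bits between arrivals, and may use in its queries and outputs any names of elements that have already arrived.

Take $N=\lceil(s+1)/\varepsilon\rceil$, and append to each name an independent uniform tag of $\lceil3/\varepsilon\rceil$ bits. In both bad events, replace "stores" by "uses at a later time". The coupling is unchanged, so only the two probabilities need new bounds.

For the first event, fix $i$, the coins, and all tags outside one batch. Oracle answers in the null run depend only on positions. So each state at the end of the batch determines the list of names from that batch that the run would use later if all were valid. The probability that, for some state, the first $j$ distinct names on its list are valid is at most $2^{s-j}$. The expected number of elements of the batch used later is therefore at most $s+1$, and the first event has probability at most $\varepsilon$.

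For the second event, fix the coins and all tags after phase 1. Each state at the end of phase 1 determines, for every $i$, the first name from group $i$ that the null run for $i$ would use afterwards, if any. The probability that, for some state, at least $\varepsilon N$ of these names are valid is at most $2^s\,2^N\,2^{-3N}\le\varepsilon$. So the second event has probability at most $2\varepsilon$.

## 5. Numerical bounds

### 5.1 Proof that $\alpha^*\ge0.45$

Let $n\ge8$ be a multiple of $4$, and let $F$ be an $n$-template. For multiples of $1/n$ define

$$P(x)=\varphi(xn),\qquad r(x)=1-F(0,xn,0,1),\qquad\Psi(e,x)=F(en,xn,1,0),$$

and put $u=P(1)$. Then $P$ is concave and nondecreasing, $r$ is convex and nonincreasing, and $r\le1-P$. The value of $F$ is $(1+u-r(1))/2$.

Since $F(0,xn,1,1)=1$, conditions (T2)–(T4) give

$$P(x)+r(x)\le\Psi(0,x)\le\Psi(e,x)\le P(e+x)+n\big[P(e+1/n)-P(e)\big].$$

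For $z>x+e$, concavity in the first argument and $\Psi(z-x,x)\ge P(z)$ also give

$$\Psi(e,x)\ge\Big(1-\frac e{z-x}\Big)\Psi(0,x)+\frac e{z-x}\,P(z).$$

Average these inequalities over $e\in[a,b)$, and let $\bar e=(a+b)/2$. By concavity of $P$,

$$(1-\omega)\big[r(x)+P(x)\big]+\omega P(z)\le P(x+\bar e)+\frac{P(b)-P(a)}{b-a}+O(1/n).$$

This holds both for $\omega=0$ and for $\omega=\bar e/(z-x)$ with $z\ge x+b$. We use five instances, with $z=7/2$ in the first two, and omit the $O(1/n)$ terms.

| $x$ | $[a,b)$ | $\omega$ | Inequality |
|---|---|---|---|
| $0$ | $[0,\frac12)$ | $\frac1{14}$ | $13r(0)\le14P(\frac14)+28P(\frac12)-P(\frac72)$ |
| $\frac14$ | $[\frac12,1)$ | $\frac3{13}$ | $10r(\frac14)\le39u-10P(\frac14)-26P(\frac12)-3P(\frac72)$ |
| $2$ | $[1,2)$ | $0$ | $r(2)\le P(\frac72)-u$ |
| $3$ | $[1,3)$ | $0$ | $r(3)\le P(5)-P(3)+\frac12(P(3)-u)$ |
| $5$ | $[1,3)$ | $0$ | $r(5)\le P(7)-P(5)+\frac12(P(3)-u)$ |

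Add the first three rows with weights $5$, $6$ and $23$. Concavity gives $3P(\frac12)\ge2P(\frac14)+u$, so

$$65r(0)+60r(\tfrac14)+23r(2)\le211u+10P(\tfrac14)-16P(\tfrac12)\le206u .$$

The last three rows and $r\le1-P$ give

$$r(2)+r(\tfrac72)\le1-u,\qquad r(3)+r(5)+r(7)\le1-u .$$

Add these three inequalities with weights $11$, $186$ and $20$. The right side is $2060u+206$. On the left, the values of $r$ have total weight $2060$, and their arguments have weighted mean $1994/2060<1$. Since $r$ is convex and nonincreasing,

$$r(1)\le u+0.1+O(1/n).$$

Therefore $\lambda_n\ge0.45-O(1/n)$, and $\alpha^*\ge0.45$. ∎

### 5.2 Proof that $\alpha^*<0.485$

For real $t,e,x\ge0$ let

$$Q(t)=(6.78-t)_+^2,\qquad C(t)=2.4(1-t)_+^2+1.7(1-t)_+^3,\qquad R=Q+C,$$

$$A(e,x)=\big(Q(e+x)-(4.4-e)_+^2\big)_+,\qquad B(e,x)=\big(Q(e+x)-(4.9-x)_+^2\big)_+ .$$

Define $U(e,x,y,z)$ to be $R(e+x)$, $A(e,x)$, $B(e,x)$ and $0$ for $(y,z)=(0,0),(1,0),(0,1),(1,1)$, respectively. Put $\hat F=1-U/R(0)$. Conditions (T1) and (T3) are clear.

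**Condition (T2).** The function $R$ is convex and nonincreasing. The function $A$ is continuous, and it is positive exactly on the downward-closed region $x<6.78-\max(4.4,e)$. On that region,

$$-\partial_xA=2(6.78-e-x),\qquad-\partial_eA=2\big(6.78-x-\max(4.4,e)\big).$$

Both expressions are nonnegative, nonincreasing in both variables, and at most $-R'(e+x)$. Hence $-A$ is DR, and $R(e+x)-A(e,x)$ is nonnegative and nonincreasing. The same argument applies to $B$, with the variables exchanged and $4.9$ in place of $4.4$.

The remaining condition, between $y$ and $z$, is $A+B\le R(e+x)$. It is clear if $A$ or $B$ vanishes. Otherwise $t=e+x<6.78$, and the inequality $a_+^2+b_+^2\ge\frac12(a+b)_+^2$ gives

$$A+B-R(t)\le(6.78-t)^2-\tfrac12(9.3-t)^2-C(t).$$

For $t\ge1$ the right side is negative, since $(6.78-t)/(9.3-t)\le5.78/8.3<1/\sqrt2$. For $t=1-s$ with $s\in[0,1]$, it equals

$$-1.0366+3.26s-1.9s^2-1.7s^3\le-0.1366+0.085s<0 .$$

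Here we used $s^2\ge s-\frac14$ and $s^3\ge\frac34s-\frac14$.

**Condition (T4).** We first show that

$$R(e)-A(e,0)=(4.4-e)_+^2+C(e)\le-R'(e). \tag{5}$$

For $e=1-s\in[0,1]$, the right side minus the left side is $1.7s^2(1-s)\ge0$. For $e\in[1,4.4]$, inequality (5) reads $(4.4-e)^2\le2(6.78-e)$. This holds at both endpoints, and hence throughout by convexity. For $e\ge4.4$, the left side is zero.

Fix $\gamma>1$ and let $F_n(e,x,y,z)=\hat F(\gamma e/n,\gamma x/n,y,z)$. On $[0,4.4]$, the quantity $n[R(t)-R(t+\gamma/n)]$ converges uniformly to $-\gamma R'(t)$, and $-R'$ is bounded away from zero. So (5) implies (T4) for all large $n$, and $F_n$ is an $n$-template.

Letting $n\to\infty$ and then $\gamma\to1$ gives

$$\alpha^*\le1-\frac{R(1)+B(0,1)}{2R(0)}=1-\frac{33.4084+18.1984}{100.1368}<0.485 .$$

This completes the proof of Theorem 1. ∎
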